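\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathrm m}
\newcommand{\ul}{\underline{\ell}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The random-cluster model in high genus]{The random-cluster model on maps of high genus:\\ free energy and a discontinuous transition for $q>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, up to subexponential factors, the partition function of the random-cluster model on maps whose genus is proportional to their size, for every cluster weight $q>0$ and every temperature. The answer is a variational formula involving two planar generating functions. The proof combines a decomposition into clusters with a comparison principle for Tutte's equations, and uses no integrable hierarchy.

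As an application, we consider Boltzmann maps of large genus, and prove that a cluster carrying a positive fraction of the genus appears continuously if $q\le 2$ and discontinuously if $q>2$. This includes the Potts models with three and four states.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Maps decorated with a spin system are the discrete models of two-dimensional gravity coupled to matter. In the planar case, the Ising model was solved by Boulatov and Kazakov~\cite{BK}. Bijective solutions were given by Bousquet-M\'elou and Schaeffer~\cite{BMS} and by Albenque, M\'enard and Tokka~\cite{AMT}, and an analytic one by Duits, Hayford and Lee~\cite{DHL}. The Potts model and its random-cluster representation are also well understood on planar maps, through functional equations~\cite{BBM}, loop decompositions~\cite{BBG} and encodings by walks~\cite{She}. There the special value of the cluster weight is $q=4$. It is also the value above which the transition on the square lattice is discontinuous~\cite{DST,DGHMT}.

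When the genus is proportional to the size, maps are locally hyperbolic and their enumeration is much harder. Without matter, it was carried out up to subexponential factors by Budzinski and Louf, for triangulations~\cite{BL1} and for bipartite maps~\cite{BL2}. Their proofs use recurrences derived from integrable hierarchies. Bousquet-M\'elou, Carrance and Louf~\cite{BCL} obtained such an equation for the Ising model on cubic maps, with the high genus regime as a stated goal, and positive genus is also the direction proposed in~\cite{AMT}. We know of no equation of this kind for a general value of $q$.

\smallskip

In this article, we solve the random-cluster model in high genus for every real $q>0$. Give a weight $\alpha$ to open edges, $\beta$ to closed edges and $q$ to clusters, and let $F_g$ be the total weight of the configurations of genus $g$. Assume that $(\alpha,\beta)$ lies inside the domain of convergence of the planar series. From the planar disk functions of the clusters and of the dual clusters, we build two non-decreasing functions $W_A$ and $W_B$, and we prove in Theorem~\ref{th:main} that
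\[
F_g=(2g)!\,\cA^{-2g}\,e^{o(g)},\qquad\text{where}\qquad \cA=\min_a\big(W_A(a)+W_B(1-a)\big).
\]
Theorem~\ref{th:size} gives the corresponding formula for maps with $n$ edges and genus $g\sim\theta n$, for every $\theta\in(0,1/2)$ and every temperature.

The minimizer has a geometric meaning. By Theorem~\ref{th:giant}, a single cluster carries a fraction $W_A(a)/\cA$ of the genus, and the other clusters carry almost none. The analysis of the minimizer leads to Theorem~\ref{th:transition}: this fraction leaves $0$ continuously if $q\le2$, and it jumps if $q>2$. The threshold is thus the one found on the complete graph by Bollob\'as, Grimmett and Janson~\cite{BGJ}, and not the planar one. It holds in the whole subcritical domain, however close to the planar critical line.

\smallskip

The growth $(2g)!$ was predicted by Shenker~\cite{Shenker}. For one-matrix models, the constant $\cA$ is predicted to be the height of a barrier in the effective potential of one eigenvalue, see David~\cite{David} and Mari\~no, Schiappa and Weiss~\cite{MSW}. The functions $W_A$ and $W_B$ are effective potentials of this type. Factorial upper bounds for the topological recursion were proved by Borot, Eynard and Giacchetto~\cite{BEG}.

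Several of our tools are borrowed. The decomposition into clusters is the one of Borot, Bouttier and Guitter~\cite{BBG}, and its reduction to a core in positive genus is close to the nesting graphs of Borot and Garcia-Failde~\cite{BGF}. The function $\kappa$ below is the Laplace transform of Budd's peeling step distribution~\cite{Budd}, and exponential tilts of it underlie hyperbolic random maps~\cite{Curien,BL2}. Checking a guessed asymptotic formula against a positive recurrence is the approach of Elvey Price, Fang, Louf and Wallner~\cite{EFLW} for unicellular maps. The main new ingredient is a family of supersolutions of Tutte's equations, for arbitrary face weights and any number of boundaries, which is sharp at the exponential scale.

The transition is established at fixed weights $(\alpha,\beta)$, where the size is random and of order $g$. We do not determine its order at a fixed ratio $g/n$, and we do not prove that the energy jumps.

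\medskip

\textbf{Outline.} Section~\ref{sec1} presents the model, its decomposition into clusters and the planar generating functions. Section~\ref{sec2} proves matching upper and lower bounds for undecorated maps with boundaries. Section~\ref{sec3} glues these bounds together to obtain the free energy. Section~\ref{sec4} deals with the phase transition.

\section{Preliminaries and background}\label{sec1}

\subsection{The model}
Maps are connected and orientable, and may have loops and multiple edges. A \emph{configuration} is a map $\m$ with a subset $\omega$ of its edges. These edges are \emph{open} and the other ones are \emph{closed}. The \emph{clusters} are the connected components of $(\mathrm V(\m),\omega)$, and $k(\omega)$ is their number. We fix $q>0$ and set
\[
Z_{n,g}(v)=\sum_{\m}\sum_{\omega}v^{|\omega|}q^{k(\omega)},\qquad
F_g(\alpha,\beta)=\sum_{n\ge1}\frac{\beta^n}{2n}\,Z_{n,g}(\alpha/\beta),
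\]
where $\m$ runs over rooted maps of genus $g$ with $n$ edges. Thus $F_g$ counts unrooted configurations, each divided by its number of automorphisms. For integer $q$, the sum over $\omega$ is the partition function of the $q$-state Potts model with a weight $1+v$ per monochromatic edge.

The \emph{subcritical domain} $\cD$ is the interior of $\{(\alpha,\beta)\in(0,\infty)^2:F_0<\infty\}$. It is stable under decreasing either coordinate, and it is convex in the variables $(\log\alpha,\log\beta)$. On $\cD$, the planar series remains finite if each map is weighted by any power of its size.

Throughout, $K$ denotes a finite constant which may change from line to line. It never depends on a genus, a length or a number of boundaries.

\subsection{Maps with boundaries and Tutte's equations}
Fix a weight $\alpha$ per edge and weights $t_k\ge0$. Let $M_g(\ell_1,\dots,\ell_b)$ be the total weight of the maps of genus $g$ with $b$ labeled rooted faces of degrees $\ell_1,\dots,\ell_b$, called \emph{boundaries}, when every other face of degree $k$ has weight $t_k$. We set $M_0(0)=1$, and every other term with a zero length vanishes. The \emph{complexity} of such a map is $m=2g-2+b$. \emph{Disks} have complexity $-1$ and \emph{cylinders} have complexity $0$. We write $w_\ell=M_0(\ell)$ and $C(\ell,\ell')=M_0(\ell,\ell')$.

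Erasing the root edge of the first boundary gives Tutte's equation~\cite{WL,Eynard}. For $\ell\ge1$ and $\ul=(\ell_2,\dots,\ell_b)$,
\begin{equation}\label{eq:tutte}
\begin{aligned}
\alpha^{-1}M_g(\ell,\ul)={}&\sum_{k\ge1}t_k\,M_g(\ell+k-2,\ul)+\sum_{r=2}^b\ell_r\,M_g(\ell+\ell_r-2,\ul\setminus\ell_r)\\
&+\sum_{i+j=\ell-2}\Big(M_{g-1}(i,j,\ul)+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=\ul}}M_{g_1}(i,I)\,M_{g_2}(j,J)\Big).
\end{aligned}
\end{equation}
Suppose that $m\ge0$. The first sum and the terms containing a disk are the \emph{planar moves}. They preserve the complexity, and act on the first length through the operator
\[
(\cP f)(\ell)=\sum_{k\ge1}t_kf(\ell+k-2)+2\sum_{j\ge0}w_jf(\ell-2-j),
\]
where $f$ vanishes on non-positive integers. The second sum is made of \emph{joins}, and the remaining terms are \emph{cuts}. Both decrease the total complexity by one. We set
\begin{equation}\label{eq:kappa}
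\kappa(x)=\sum_{k\ge1}t_kx^{k-2}+2\sum_{j\ge0}w_jx^{-j-2},
\end{equation}
so that $f(\ell)\le x^\ell$ for all $\ell$ implies $(\cP f)(\ell)\le\kappa(x)x^\ell$.

\subsection{Decomposition into clusters}\label{sub:decomp}
The duals of the closed edges form the \emph{dual clusters}. We call clusters \emph{nodes of type $A$}, and dual clusters \emph{nodes of type $B$}. Each node inherits a cyclic order around its vertices, so it is itself a map, with its own genus and its own faces. An isolated vertex has one face, of degree $0$.

Join the center of each face of $\m$ to each of its corners. Together with the open edges and the duals of the closed edges, this divides the surface into triangles, which are arranged in rings. Each ring lies between a face of a cluster and a face of a dual cluster. If their degrees are $k$ and $l$, the ring is a cyclic shuffle of $k+l\ge1$ triangles. Conversely, any connected gluing of nodes along rings comes from a unique configuration.

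Two given faces of degrees $k,l\ge1$ can be glued in $\frac{(k+l-1)!}{(k-1)!\,(l-1)!}$ ways. Hence, if we sum over nodes with rooted faces, each ring has weight
\[
r_{k,l}=\frac1{k+l}\binom{k+l}{k},
\]
and this also holds when $k=0$ or $l=0$. The nodes and the rings form a connected bipartite graph. A node $v$ of genus $g_v$ with $b_v$ incident rings has complexity $m_v=2g_v-2+b_v$, and Euler's formula gives $\sum_vm_v=2g-2$.

We now use two systems of weights. System $A$ has edge weight $\alpha$, system $B$ has edge weight $\beta$, and their face weights are defined, by induction on the number of edges, by
\begin{equation}\label{eq:dress}
t^A_k=k\sum_{l\ge0}r_{k,l}\,w^B_l,\qquad t^B_l=q\,l\sum_{k\ge0}r_{k,l}\,w^A_k.
\end{equation}
Thus the weight of a face counts all the ways to fill it with a tree of planar nodes.

For $g\ge2$, the \emph{core} of a configuration is obtained by repeatedly deleting the planar nodes incident to a single ring. This preserves $\sum_vm_v$, where $b_v$ now counts the remaining rings. Summing over the deleted parts, a node of the core has weight $qM^A_{g_v}$ or $M^B_{g_v}$, its boundaries being the faces which touch the remaining rings. All nodes of the core have $m_v\ge0$. Those with $m_v=0$ are cylinders, and those with $m_v\ge1$ are called \emph{essential}. Essential nodes are linked by \emph{chains}, which are alternating sequences of rings and cylinders. We denote by $E$ the number of chains, and by $m_A$ and $m_B$ the total complexity of each type in the core, so that $m_A+m_B=2g-2$.

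\subsection{The planar generating functions}
From now on $(\alpha,\beta)\in\cD$. Since a map with a boundary of length $\ell$ has at least $\ell/2$ edges, multiplying $\alpha$ and $\beta$ by $1+\eta$ multiplies $w^A_\ell$ and $w^B_\ell$ by at least $(1+\eta)^{\ell/2}$. We call this operation an \emph{inflation}. For small $\eta$, it stays in $\cD$.

\begin{lemm}\label{lem:c}
The limits $c_A=\lim(w^A_\ell)^{1/\ell}$ and $c_B=\lim(w^B_\ell)^{1/\ell}$ exist. They are positive and continuous on $\cD$, and $c_A+c_B<1$.
\end{lemm}
\begin{proof}
The sum $q\sum r_{k,l}w^A_kw^B_l$ counts planar configurations with a marked ring, so it is finite. By~\eqref{eq:tutte}, $w^A_1>0$ and $w^A_{i+j+2}\ge\alpha w^A_iw^A_j$, and similarly for $B$. Hence all these numbers are positive and finite, and the limits exist by Fekete's lemma. The largest term of the sum with $k+l=N$ is $(c_A+c_B)^Ne^{o(N)}$, so $c_A+c_B\le1$. Applying this after an inflation makes the inequality strict. Finally, $\log c_A$ and $\log c_B$ are finite limits of convex functions of $(\log\alpha,\log\beta)$, hence are continuous.
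\end{proof}

Set $R_A=1-c_B$ and $R_B=1-c_A$. Let $w_A(x)=\sum_{\ell\ge0}w^A_\ell x^{-\ell-1}$, and define $w_B$ likewise. The two functions that govern the model are
\begin{equation}\label{eq:Y}
Y_A(x)=\frac x\alpha-2w_A(x)-w_B(1-x),\qquad Y_B(x)=\frac x\beta-2w_B(x)-q\,w_A(1-x).
\end{equation}
Their \emph{effective potentials} are
\begin{equation}\label{eq:W}
W_A(x)=\int_{c_A}^x\max(Y_A(y),0)\,dy,\qquad W_B(x)=\int_{c_B}^x\max(Y_B(y),0)\,dy,
\end{equation}
for $x$ in $[c_A,R_A]$ and $[c_B,R_B]$ respectively. Note that $W_A\le1/(2\alpha)$ and $W_B\le1/(2\beta)$. In statements which hold for both types, we drop the index and write $\alpha$ for the edge weight.

\begin{lemm}\label{lem:Y}
The function $Y$ is continuous on $[c,R]$ and has the following properties.
\begin{enumerate}
\item $Y(x)/x=1/\alpha-\kappa(x)$.
\item $Y^2$ extends analytically to $|x|<R$, jointly with the parameters, and has a simple zero at $c$.
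\item There is $\bar x\in(c,R]$ such that $Y>0$ on $(c,\bar x)$ and $Y<0$ on $(\bar x,R]$. If $\bar x<R$, it is a simple zero of $Y$.
\item $\log W$ is concave on $(c,R]$.
\end{enumerate}
\end{lemm}
\begin{proof}
By~\eqref{eq:dress}, $\sum_kt^A_kx^{k-1}=w_B(1-x)$ and $\sum_lt^B_lx^{l-1}=qw_A(1-x)$. These series have radii $R_A$ and $R_B$, and (1) follows.

Write $Y=Q-2w$ with $Q(x)=x/\alpha-\sum_kt_kx^{k-1}$. For disks, \eqref{eq:tutte} says that the Laurent series of $Qw-w^2$ in the annulus $c<|x|<R$ has no negative power. Hence $Y^2=Q^2-4(Qw-w^2)$ extends to $|x|<R$. Joint analyticity follows from Cauchy's formula. By Pringsheim's theorem $w$ is singular at $c$, so $Y^2$ has a zero of odd order there. In particular $Y(c)=0$ and $w(c)<\infty$. This holds for both types, so $Y$ is also continuous at $R$.

Let primes refer to a small inflation. Then $c<c'<R'\le R$, and
\[
Y(c')/c'=1/\alpha-\kappa(c')>1/\alpha'-\kappa'(c')=0 .
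\]
By~\eqref{eq:kappa}, $Y(x)/x$ is strictly concave in $\log x$. It vanishes at $c$ and is positive at $c'$, which gives (3). Concavity also gives $Y(x)\ge(x-c)/K$ near $c$. So the zero of $Y^2$ has order at most two, and it is simple.

Finally, $xY(x)$ is log-concave in $\log x$ on $(c,\bar x)$. So is its primitive $W$ with respect to $\log x$. Since $W$ is non-decreasing, $\log W$ is also concave in $x$.
\end{proof}

It follows that $W(x)$ is jointly continuous in $(x,\alpha,\beta)$, and is of order $(x-c)^{3/2}$ near $c$. It is continuously differentiable in these variables for $c<x<R$, because $Y$ vanishes at the moving endpoints of $\{Y>0\}$ and its derivatives are integrable at $c$.

\begin{lemm}\label{lem:cyl}
For every $y>c$, we have $C(\ell,\ell')\le Ky^{\ell+\ell'}$.
\end{lemm}
\begin{proof}
We may assume that $y<\bar x$. Equation~\eqref{eq:tutte} reads $\alpha^{-1}C=\cP C+\ell'w_{\ell+\ell'-2}$, and the last term is at most $K_1y^{\ell+\ell'}$ for some $K_1$. Since $1/\alpha-\kappa(y)=Y(y)/y>0$, an induction on the maximal number of edges gives the bound with $K=K_1y/Y(y)$.
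\end{proof}

\section{Maps with boundaries in high genus}\label{sec2}

In this section, we work with one of the two systems of weights. We show that maps of complexity $m$ and total boundary length $L$ have weight approximately $m!\,\min_xx^LW(x)^{-m}$.

\subsection{The upper bound}
Tutte's equation becomes linear if we allow several components. Let $D_m(\ell_1,\dots,\ell_b)$ be the total weight of the collections of maps which share the $b$ labeled boundaries and have total complexity $m$, where each map has at least one boundary and complexity at least $1$. We have $D_0(\emptyset)=1$, and $D_m$ vanishes if $b>3m$.

\begin{prop}\label{prop:upper}
Let $x\in(c,R)$ and $\delta>0$. There is $K$ such that, for all $m$ and all lengths with sum $L$,
\[
D_m(\ell_1,\dots,\ell_b)\le K\,m!\,(b!)^{2/5}\,x^L\Big(\frac{1+\delta}{W(x)}\Big)^m .
\]
\end{prop}

The bound is proved for a whole interval of values of $x$ at once. At each step of the induction, we only need to check it for the value of $x$ at which it is strongest.

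\begin{proof}
Fix $\delta\in(0,1)$ and $c<y<x_1<x_2<\bar x$. For $x\in(x_1,x_2]$, set
\[
B(x)=(1-\delta)\big(W(x)-W(x_1)\big).
\]
Fix an integer $b_0\ge2/\delta$, and let
\[
\gamma_b=\max\big(1,(b/b_0)^{2/5}\big),\qquad \mu_m=\max\big(m,K_0\,m^{4/5}\big),
\]
where $K_0$ will be chosen below. We claim that, for all $x\in(x_1,x_2]$,
\begin{equation}\label{eq:claim}
D_m(\ell_1,\dots,\ell_b)\le U_x(m,b,L):=\mu_1\cdots\mu_m\,\gamma_1\cdots\gamma_b\,x^LB(x)^{-m}.
\end{equation}
This is enough. Indeed $\mu_m=m$ for large $m$ and $\gamma_b\le b^{2/5}$. For the value $x$ of the statement, we take $x_1$ close to $c$, take $x_2$ slightly below $\min(x,\bar x)$, and use~\eqref{eq:claim} at $x_2$ with a smaller $\delta$.

We prove~\eqref{eq:claim} for the collections with at most $N$ edges, by induction on $N$. It is clear if $N=0$, $m=0$ or $b=0$. Otherwise, we may assume that $b\le3m$ and that $\ell_1$ is the smallest length. Since $B(x_1)=0$, the function $x\mapsto x^LB(x)^{-m}$ attains its minimum on $(x_1,x_2]$. It suffices to prove~\eqref{eq:claim} at such a point $x$. The derivative there is non-positive, that is,
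\begin{equation}\label{eq:foc}
\frac{L\,B(x)}{m\,x}\le B'(x)=(1-\delta)Y(x).
\end{equation}
Apply~\eqref{eq:tutte} to the component of the first boundary. We bound the resulting terms with the induction hypothesis at this $x$, and divide them by $U_x(m,b,L)$.

\emph{Planar moves} contribute at most $\kappa(x)$.

\emph{Cuts and joins which create no cylinder} give
\[
\sum_{i+j=\ell_1-2}D_{m-1}(i,j,\ul)+\sum_{r\ge2}\ell_r\,D_{m-1}(\ell_1+\ell_r-2,\ul\setminus\ell_r).
\]
We have $\ell_1\le L/b$. Moreover $\gamma_{b+1}=1$ if $b<b_0$, and $\gamma_{b+1}\le2b/b_0\le\delta b$ otherwise. By~\eqref{eq:foc}, these terms contribute at most
\[
\frac{B(x)}{\mu_m\,x^2}\,\big(\gamma_{b+1}\ell_1+L-\ell_1\big)\le\frac{(1+\delta)L\,B(x)}{m\,x^2}\le(1-\delta^2)\frac{Y(x)}x .
\]

\emph{Cuts and joins which create a cylinder} give
\begin{align*}
&2\sum_{r\ge2}\ \sum_{i+j=\ell_1-2}C(i,\ell_r)\,D_{m-1}(j,\ul\setminus\ell_r)+\sum_{i+j=\ell_1-2}C(i,j)\,D_{m-1}(\ul)\\
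&+\sum_{r\ne s}\Big(\ell_r\,C(\ell_1+\ell_r-2,\ell_s)+\sum_{i+j=\ell_1-2}C(i,\ell_r)\,C(j,\ell_s)\Big)D_{m-1}(\ul\setminus\{\ell_r,\ell_s\}),
\end{align*}
with $r,s\ge2$. We bound each cylinder by Lemma~\ref{lem:cyl}. Since $y<x_1$, the sums over $i$ and the factor $\ell_r$ are absorbed by powers of $y/x$. As $B$ is bounded, the contribution is at most
\[
\frac K{\mu_m}\Big(\frac b{\gamma_b}+\frac{b^2\,\mathbf 1_{b\ge3}}{\gamma_b\gamma_{b-1}\gamma_{b-2}}\Big)\le\frac{K\,b^{4/5}}{\mu_m}\le\frac K{K_0},
\]
where $K$ depends neither on $x$ nor on $K_0$. We choose $K_0$ so that this is at most $\delta^2Y(x)/x$ on $[x_1,x_2]$.

The three contributions add up to at most $\kappa(x)+Y(x)/x=1/\alpha$. This proves~\eqref{eq:claim}.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
Let $x\in(c,\bar x)$ and $m=2g-1$. If $g\to\infty$ and $L/m\to xY(x)/W(x)$, then
\[
M_g(L)\ge m!\,x^L\,W(x)^{-m}\,e^{-o(m)}.
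\]
\end{prop}

\begin{proof}
We first derive a closed inequality in the complexity and the total length. We then follow one trajectory of the associated random walk.

Fix a large integer $J$ and set $\ell_0=J^2+3$. For $j\ge-1$, let $T_j(L)$ be the minimum of $M_h(\ell_1,\dots,\ell_b)$ over all $h\ge0$ and $b\ge1$ with $2h-2+b=j$, and all lengths $\ell_i\ge\ell_0$ with sum $L$. In particular $T_{-1}(L)=w_L$ and $M_g(L)\ge T_m(L)$ for $L\ge\ell_0$.

Let $j\ge0$ and apply~\eqref{eq:tutte} repeatedly to a shortest boundary $\ell_1$. We keep only the sequences of at most $J$ planar moves, each changing the length by at most $J$, followed by a join or by a cut which lowers the genus. Let $d$ be the total change in length, including the final $-2$, so that $|d|<\ell_0$. Let $\sigma(d)$ be the total weight of the sequences with change $d$, without the choices involved in the last move. Then
\[
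\hat\sigma(z):=\sum_d\sigma(d)z^d=\alpha z^{-2}\sum_{p=0}^J\big(\alpha\kappa_J(z)\big)^p,
\]
where $\kappa_J$ is the truncation of~\eqref{eq:kappa} to the exponents in $[-J,J]$. By Lemma~\ref{lem:Y},
\begin{equation}\label{eq:sigma}
\hat\sigma(z)\xrightarrow[J\to\infty]{}\frac1{zY(z)}
\end{equation}
locally uniformly on $(c,\bar x)$, together with the derivatives.

There are $L-\ell_1$ choices for a join, and they keep all lengths at least $\ell_0$. If $h\ge1$, at least $\ell_1-3\ell_0$ cuts do the same. If $h=0$, then $\ell_1\le L/(j+2)$. In both cases,
\begin{equation}\label{eq:T}
T_j(L)\ge\Big(\frac{j+1}{j+2}\,L-3\ell_0\Big)\sum_d\sigma(d)\,T_{j-1}(L+d),
\end{equation}
as soon as the prefactor is positive.

Now set $\eps=W(x)/m$, and define $x_j\in[c,x]$ by $W(x_j)=j\eps$ for $0\le j\le m$. Fix a small $\eta>0$ and let $j_0=\lceil\eta m\rceil$. In the rest of the proof, error terms refer to the limit $m\to\infty$, then $J\to\infty$, then $\eta\to0$.

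Let $(d_j)_{j_0<j\le m}$ be independent variables, where $d_j$ has law $\sigma(d)x_j^d/\hat\sigma(x_j)$. Set $L_m=L$ and $L_{j-1}=L_j+d_j$. By~\eqref{eq:sigma}, the mean of $d_j$ is close to $-(zY)'/Y$ at $z=x_j$. On the other hand, $x_j-x_{j-1}\sim\eps/Y(x_j)$. The steps are bounded, so by Kolmogorov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:traj}
L_j=(1+o(1))\,x_jY(x_j)/\eps\qquad\text{for all }j_0\le j\le m .
\end{equation}
Iterating~\eqref{eq:T} along these trajectories, we get
\[
T_m(L)\ge\mathbb E\Big[\mathbf 1_{\eqref{eq:traj}}\ T_{j_0}(L_{j_0})\prod_{j_0<j\le m}(1+o(1))\,L_j\,\hat\sigma(x_j)\,x_j^{-d_j}\Big].
\]

We estimate each factor on the event~\eqref{eq:traj}. First, $L_j\hat\sigma(x_j)=(1+o(1))/\eps$. Next, $W$ and $Y$ vanish at $c$ with exponents $3/2$ and $1/2$, so $L_{j_0}$ is of order $\eta^{1/3}m$. It is thus $o(m)$, and much larger than $j_0$. Using~\eqref{eq:T} with $d=-2$ only, for which $\sigma(-2)\ge\alpha$, we obtain
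\[
T_{j_0}(L_{j_0})\ge(\alpha L_{j_0}/5)^{j_0+1}\,w_{L_{j_0}-2j_0-2}=\eps^{-j_0}e^{o(m)}.
\]
Finally, a summation by parts gives
\[
-\sum_jd_j\log x_j=L\log x-\int_c^x\frac{zY(z)}{\eps}\,\frac{dz}z+o(m)=L\log x-m+o(m).
\]
Altogether $T_m(L)\ge\eps^{-m}e^{-m}x^Le^{o(m)}$, and Stirling's formula concludes the proof.
\end{proof}

\section{Enumerative consequences}\label{sec3}

In this section, we glue the estimates of Section~\ref{sec2} along the rings to compute the free energy.

\subsection{The free energy}
For $a\in[c_A,1-c_B]$, set
\[
S(a)=W_A(a)+W_B(1-a),\qquad\lambda(a)=\frac{W_A(a)}{S(a)}.
\]
The function $S$ is positive, and $\lambda(\cdot)$ increases continuously from $0$ to $1$. We define
\[
\cA=\min_aS(a),\qquad\Lambda=\{\lambda(a):S(a)=\cA\}.
\]

\begin{theo}\label{th:main}
For every $q>0$ and every $(\alpha,\beta)\in\cD$, as $g\to\infty$,
\[
F_g(\alpha,\beta)=(2g)!\,\cA^{-2g}\,e^{o(g)}.
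\]
\end{theo}

The result at fixed size involves the following function of $\lambda\in[0,1]$, where $0^0=1$:
\begin{equation}\label{eq:Phi}
\Phi(\lambda)\equiv\Phi(\lambda;\alpha,\beta)=\log\frac{\lambda^\lambda(1-\lambda)^{1-\lambda}}{\max_aW_A(a)^\lambda\,W_B(1-a)^{1-\lambda}} .
\end{equation}
It is continuous in $\lambda$, and the maximum equals the supremum over $a\in(c_A,1-c_B)$.

\begin{theo}\label{th:size}
Let $q,v>0$, and let $t_c$ be the radius of convergence of $\sum_nZ_{n,0}(v)t^n$. If $n\to\infty$ and $g/n\to\theta\in(0,1/2)$, then
\[
\frac1n\log\frac{Z_{n,g}(v)}{(2g)!}\ \longrightarrow\ \sup_{0\le\lambda\le1}\ \inf_{0<t<t_c}\big(2\theta\,\Phi(\lambda;vt,t)-\log t\big).
\]
\end{theo}

In both cases, we show that $\Phi(\lambda)$ is the exponential rate of the configurations with $m_A\approx2\lambda g$. The link with $\cA$ is the following.

\begin{lemm}\label{lem:Phi}
The maximum of $\Phi$ is $-\log\cA$, and it is attained exactly on $\Lambda$.
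\end{lemm}
\begin{proof}
Given $\lambda$, choose $a$ with $\lambda(a)=\lambda$. Using this $a$ in~\eqref{eq:Phi} gives $\Phi(\lambda)\le-\log S(a)\le-\log\cA$. The last inequality is strict if $\lambda\notin\Lambda$.

Conversely, let $a$ minimize $S$ and let $\lambda=\lambda(a)$. We need to check that $a$ achieves the maximum in~\eqref{eq:Phi}. If $a$ is an endpoint, then $\lambda\in\{0,1\}$ and this follows from monotonicity. Otherwise, the function $\lambda\log W_A(\cdot)+(1-\lambda)\log W_B(1-\cdot)$ has derivative $S'(a)/S(a)=0$ at $a$, and it is concave by Lemma~\ref{lem:Y}.
\end{proof}

\subsection{Summing over the cores}
We index vectors and matrices by pairs made of a type and a positive length. Let $\mathbf r$ be the symmetric matrix of ring weights, which links opposite types. Let $\mathbf C$ be the block diagonal matrix with blocks $qC^A$ and $C^B$. The total weight of the chains between two boundaries is given by
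\[
\mathbf G=\mathbf r+\mathbf{rCr}+\mathbf{rCrCr}+\cdots .
\]

\begin{lemm}\label{lem:chain}
Let $x_A>c_A$ and $x_B>c_B$ with $x_A+x_B<1$, and let $\mathbf x$ be the vector with entries $x_A^k$ and $x_B^l$. Then $\langle\mathbf x,\mathbf{Gx}\rangle<\infty$.
\end{lemm}
\begin{proof}
Let primes refer to a small inflation by $1+\eta$. Let $\mathbf y$ be defined like $\mathbf x$, with $c_A<y_A<\min(x_A,c_A\sqrt{1+\eta})$ and the same condition for $B$. Let $\mathbf w'$ have entries $qw'^A_k$ and $w'^B_l$, so that $\mathbf y\le K\mathbf w'$. A chain closed by a disk at each end is a planar configuration with two marked nodes. Hence
\[
\langle\mathbf y,\mathbf{Gy}\rangle\le K\langle\mathbf w',\mathbf G'\mathbf w'\rangle<\infty .
\]
Next, $\langle\mathbf x,\mathbf{rx}\rangle\le-2\log(1-x_A-x_B)<\infty$, so Lemma~\ref{lem:cyl} gives $\mathbf{Crx}\le K\mathbf y$. The result follows from the identity $\mathbf G=\mathbf r+\mathbf{rCr}+\mathbf{rCGCr}$.
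\end{proof}

\begin{prop}\label{prop:glue}
Let $x_A,x_B$ be as in Lemma~\ref{lem:chain} and let $\delta>0$. The total weight of the configurations of genus $g\ge2$ with given $m_A$, $m_B$ and $E$ is at most
\begin{equation}\label{eq:glue}
\frac{K^{E+1}}{((2E)!)^{1/10}}\ m_A!\,m_B!\,\Big(\frac{1+\delta}{W_A(x_A)}\Big)^{m_A}\Big(\frac{1+\delta}{W_B(x_B)}\Big)^{m_B}.
\end{equation}
Consequently, for every $\delta>0$, each $\lambda\in[0,1]$ has a neighborhood such that the configurations with $m_A/(2g-2)$ in this neighborhood have weight at most $K\,(2g)!\,e^{2g(\Phi(\lambda)+\delta)}$.
\end{prop}
\begin{proof}
Assume first that $E\ge1$. Let $b_A$ and $b_B$ be the numbers of boundaries of the essential nodes of each type, so that $b_A+b_B=2E$. We label these boundaries, which gives a factor $1/(b_A!\,b_B!)$. The essential nodes of type $B$ are then counted by $D^B_{m_B}$. Those of type $A$ are counted by $D^A_{m_A}$, with an extra factor at most $\max(q,1)^{b_A}$.

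The chains pair the boundaries in at most $(2E-1)!!\le\sqrt{(2E)!}$ ways. For each pairing, we apply Proposition~\ref{prop:upper} at $x_A$ and $x_B$, and the sum over the lengths is at most $\langle\mathbf x,\mathbf{Gx}\rangle^E$. Apart from the factors involving $m_A$ and $m_B$, we obtain at most
\[
K^{E+1}\sqrt{(2E)!}\sum_{b_A+b_B=2E}(b_A!\,b_B!)^{-3/5}.
\]
Since $b_A!\,b_B!\ge(2E)!/4^E$, this gives~\eqref{eq:glue}.

If $E=0$, the core is a single node of genus $g$. Opening one of its edges into a boundary of length two bounds its weight by $KD_{2g-1}(2)$. Proposition~\ref{prop:upper} with a smaller $\delta$ gives~\eqref{eq:glue} again.

For the last assertion, choose $a\in(c_A,1-c_B)$ almost optimal in~\eqref{eq:Phi}. Take $x_A=a$ and $x_B$ slightly below $1-a$, and sum~\eqref{eq:glue} over $E$ and $m_A$.
\end{proof}

A single long ring is enough to match this bound. For $\lambda\in(0,1)$, set $g_A=\lfloor\lambda g\rfloor$ and $g_B=g-g_A$. For large $g$, the configurations whose core is made of a cluster of genus $g_A$, a dual cluster of genus $g_B$ and one ring have total weight
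\[
H_g=q\sum_{k,l\ge1}r_{k,l}\,M^A_{g_A}(k)\,M^B_{g_B}(l).
\]

\begin{prop}\label{prop:H}
For every $\lambda\in(0,1)$, we have $H_g=(2g)!\,e^{2g\Phi(\lambda)+o(g)}$.
\end{prop}
\begin{proof}
The upper bound is contained in Proposition~\ref{prop:glue}. Let $a$ achieve the maximum in~\eqref{eq:Phi}, and set $b=1-a$. The point $a$ is not an endpoint, so
\[
\lambda\,\frac{W_A'(a)}{W_A(a)}=(1-\lambda)\,\frac{W_B'(b)}{W_B(b)}=:\rho .
\]
If $\rho>0$, we keep the term $k=\lfloor2g\rho a\rfloor$ and $l=\lfloor2g\rho b\rfloor$. Since $k/l\to a/b$, we have $r_{k,l}=a^{-k}b^{-l}e^{o(g)}$. Proposition~\ref{prop:lower} applies at $a$ and at $b$, and gives
\[
H_g\ge(2g_A)!\,(2g_B)!\,W_A(a)^{-2g_A}\,W_B(b)^{-2g_B}\,e^{-o(g)},
\]
which is the claim.

If $\rho=0$, then $\bar x_A\le a$ and $\bar x_B\le b$ are zeros of $Y_A$ and $Y_B$. We apply Proposition~\ref{prop:lower} at points slightly below them, and use $r_{k,l}\ge1/(k+l)$. As these points increase to $\bar x_A$ and $\bar x_B$, the ratios $k/g$ and $l/g$ tend to $0$, and we get the same bound.
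\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Cover $[0,1]$ by finitely many of the neighborhoods of Proposition~\ref{prop:glue}. This gives $F_g\le(2g)!\exp(2g\max\Phi+o(g))$. The reverse inequality follows from Proposition~\ref{prop:H} and the continuity of $\Phi$. We conclude with Lemma~\ref{lem:Phi}.
\end{proof}

\subsection{Maps of fixed size}

\begin{proof}[Proof of Theorem~\ref{th:size}]
Write $\psi(\lambda)$ for the infimum in the statement, and note that $(vt,t)\in\cD$ for $t<t_c$. For the upper bound, we apply Proposition~\ref{prop:glue} around each $\lambda$ with an almost optimal $t$, and extract a finite cover of $[0,1]$.

For the lower bound, it is enough to consider $\lambda\in(0,1)$. Indeed, $W_A\le1/(2vt)$ and $2\theta\log(2vt)-\log t$ is bounded below on $(0,t_c)$. Hence $\psi(\lambda)\ge(1-\lambda)\psi(0)-o(1)$ as $\lambda\to0$, and the case $\lambda\to1$ is symmetric.

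Set $\varphi(\tau)=\Phi(\lambda;ve^\tau,e^\tau)$ for $\tau<\tau_c:=\log t_c$. By Proposition~\ref{prop:H}, $\varphi$ is a limit of convex functions. Freezing the optimal $a$ in~\eqref{eq:Phi} shows that, at each point, $\varphi$ is touched from above by a differentiable function. So $\varphi$ is convex and continuously differentiable. The bounds $W_A\le1/(2vt)$ and $W_B\le1/(2t)$ give $\varphi(\tau)\ge\tau-K$. Hence $\varphi'(-\infty)\le1<1/(2\theta)$.

Let $\tau$ satisfy $2\theta\varphi'(\tau)<1$. By the exponential Chebyshev inequality, most of $H_g$ at $t=e^\tau$ comes from maps with $2g(\varphi'(\tau)+o(1))$ edges. So there is such a size $n'<n$ with
\[
Z_{n',g}\ge(2g)!\,\exp\big(2g\varphi(\tau)-n'\tau-o(g)\big).
\]
Joining two rooted maps by a new closed root edge gives $Z_{i+j+1,g}\ge Z_{i,g}Z_{j,0}$. For $g=0$, Fekete's lemma then shows that $Z_{j,0}=t_c^{-j}e^{o(j)}$. Taking $i=n'$ and $j=n-n'-1$, we obtain
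\[
\liminf\frac1n\log\frac{Z_{n,g}}{(2g)!}\ge\big(2\theta\varphi(\tau)-\tau\big)-\big(1-2\theta\varphi'(\tau)\big)(\tau_c-\tau).
\]
The first bracket is at least $\psi(\lambda)$. The product tends to $0$ when $\tau$ increases to the supremum of its allowed values, which concludes the proof.
\end{proof}

\section{Application to the phase transition}\label{sec4}

In this section, we study a random configuration of genus $g$, sampled proportionally to its weight in $F_g(\alpha,\beta)$. It has at least $2g$ edges. By Theorem~\ref{th:main} applied after an inflation, it has at most $Kg$ edges with probability tending to $1$. We set
\[
\xi=Y_B(1-c_A).
\]

\subsection{The giant cluster}

\begin{theo}\label{th:giant}
Let $q>0$, $(\alpha,\beta)\in\cD$ and $\zeta>0$. With probability tending to $1$ as $g\to\infty$, the following holds.
\begin{enumerate}
\item The largest genus of a cluster is within $\zeta g$ of $\lambda g$ for some $\lambda\in\Lambda$. The genera of the other clusters add up to at most $\zeta g$.
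\item If $\Lambda=\{0\}$ and $\xi<0$, every cluster has at most $\zeta g$ edges.
\end{enumerate}
\end{theo}

A cluster of genus $h$ has at least $2h$ edges. So if $0\notin\Lambda$, one cluster contains a positive fraction of all edges.

\begin{proof}
Fix $\eta>0$, small compared to $\zeta$. By Theorem~\ref{th:main}, Lemma~\ref{lem:Phi} and Proposition~\ref{prop:glue}, the distance from $m_A/(2g)$ to $\Lambda$ tends to $0$ in probability. The first factor of~\eqref{eq:glue} shows that $E\le\eta g$ with probability tending to $1$.

Suppose that $m_A\ge3\eta g$ and that every cluster of the core has $m_v\le m_A-\eta g$. Then the essential clusters can be divided into two groups of complexities $m',m''\ge\eta g$. We count each group by its own factor $D^A$ in the proof of Proposition~\ref{prop:glue}. This changes the constant $K$, and replaces $m_A!$ by $m'!\,m''!\le2^{-\eta g}m_A!$. So this event is exponentially unlikely. Finally, $2g_v=m_v+2-b_v$, only essential nodes have positive genus, and the sum of $|b_v-2|$ over the essential nodes is at most $2E+2$. This proves (1).

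For (2), the assumption $\xi<0$ means that $\bar x_B<1-c_A$. Choose $x_A>c_A$ and $x_B>\bar x_B$ with $x_A+x_B<1$, so that $W_B(x_B)=S(c_A)=\cA$. Choose $\alpha'>\alpha$ such that $(\alpha',\beta)\in\cD$ and $c_A(\alpha',\beta)<x_A$.

Mark a cluster with at least one edge, and give weight $\alpha'$ to its edges. Build the core without deleting the marked cluster, and treat it as essential. This changes $m_A$ by at most one. Let the marked cluster have complexity $m_*\ge-1$ and $b_*$ boundaries, of total length $L$. By Lemmas~\ref{lem:c} and~\ref{lem:cyl} and Proposition~\ref{prop:upper} at $(\alpha',\beta)$, its weight is at most $K^{m_*+2}(m_*+1)!\,(b_*!)^{2/5}x_A^L$. We repeat the proof of Proposition~\ref{prop:glue} with this extra factor. The marked configurations with $m_A\le\eta g$ then have total weight at most
\[
(2g)!\,\cA^{-2g}\,e^{K\eta g+o(g)},
\]
where $K$ does not depend on $\eta$. Hence the probability that $m_A\le\eta g$ and that some cluster has more than $\zeta g$ edges is at most $(\alpha/\alpha')^{\zeta g}e^{K\eta g+o(g)}$. It tends to $0$ if $\eta$ is small. Since $m_A/g\to0$ in probability, (2) follows.
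\end{proof}

\subsection{The order of the transition}

\begin{theo}\label{th:transition}
Let $q>0$.
\begin{enumerate}
\item Let $(\alpha_0,\beta_0)\in\cD$. Then $\Lambda=\{0\}$ at $(\alpha,\beta_0)$ for small $\alpha$, and $\Lambda=\{1\}$ at $(\alpha_0,\beta)$ for small $\beta$.
\item If $q\le2$, then $\Lambda$ is a single point $\lambda_\star$, which is continuous on $\cD$ and is positive if and only if $\xi>0$. When $\xi$ decreases to $0$ within a compact subset of $\cD$,
\[
\lambda_\star\asymp\xi^{3}\quad\text{if }q<2,\qquad\qquad\lambda_\star\asymp\xi^{3/2}\quad\text{if }q=2 .
\]
\item If $q>2$, then for every compact subset of $\cD$ there is $\lambda_0>0$ such that $\Lambda\cap(0,\lambda_0)=\emptyset$ on this subset. At every boundary point in $\cD$ of the disordered region $\cD_0=\{0\in\Lambda\}$, the set $\Lambda$ contains both $0$ and a positive value. Moreover, $\xi<0$ on $\cD_0$, and $\cA$ is not analytic at any boundary point in $\cD$ of the interior of $\cD_0$.
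\end{enumerate}
\end{theo}

In particular, for $q>2$ the genus of the giant cluster jumps along every path of $\cD$ that joins the two regions of (1). We start by locating the minimizers of $S$. For $a\in[c_A,1-c_B]$, set $f(a)=Y_A(a)$ and $h(a)=Y_B(1-a)$. Then $f(c_A)=0$, $h(c_A)=\xi$, $h(1-c_B)=0$ and
\[
S'=\max(f,0)-\max(h,0).
\]

\begin{lemm}\label{lem:min}
If $a$ minimizes $S$, then either $a=c_A$ and $f(a)\ge h(a)$, or $a=1-c_B$ and $f(a)\le h(a)$, or $a$ is an interior point and $f(a)=h(a)>0$.
\end{lemm}
\begin{proof}
At the endpoints, this follows from the sign of $S'$. At an interior minimizer $S'$ vanishes, so the only other possibility is that $f(a)\le0$ and $h(a)\le0$. But then $S(a)=\max W_A+\max W_B>S(c_A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:transition}]
(1) Let $\alpha\to0$ with $\beta=\beta_0$. Since $w^A_\ell(\alpha,\beta_0)\le(\alpha/\alpha_0)^{\ell/2}w^A_\ell(\alpha_0,\beta_0)$, we have $c_A\to0$, and $w_A(a)\to1/a$ locally uniformly in $a>0$. Fix $0<a_1<\min(q\beta_0,\,1-c_B(\alpha_0,\beta_0))$.

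For $a\le a_1$ we have $h(a)\le1/\beta_0-q/a<0$. So $S(a)=S(c_A)+W_A(a)>S(c_A)$ on $(c_A,a_1]$. On this interval $w_B(1-a)$ stays bounded, so $W_A(a_1)\to\infty$ by~\eqref{eq:Y}. Since $S(c_A)\le1/(2\beta_0)$, the point $c_A$ is eventually the only minimizer. This argument is locally uniform in $\beta_0$. The case $\beta\to0$ is the same, with the types exchanged and $q$ replaced by $1$.

(2) By~\eqref{eq:Y},
\begin{equation}\label{eq:key}
f(a)-h(a)=\frac a\alpha-\frac{1-a}\beta+w_B(1-a)+(q-2)\,w_A(a).
\end{equation}
The functions $w_A$ and $w_B$ are decreasing, so $f-h$ is strictly increasing when $q\le2$. By Lemma~\ref{lem:min}, the minimizer is unique, and it equals $c_A$ if and only if $\xi\le0$. It is continuous in the parameters because $S$ is jointly continuous.

Write $a=c_A+s$. By Lemma~\ref{lem:Y}, locally uniformly in the parameters,
\begin{equation}\label{eq:edge}
-w_A'(a)\asymp s^{-1/2}\qquad\text{and}\qquad W_A(a)\asymp s^{3/2}\qquad\text{as }s\to0,
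\end{equation}
while the other terms of~\eqref{eq:key} are analytic at $c_A$. For small $\xi>0$, the minimizer solves $\int_{c_A}^a(f-h)'=\xi$. This gives $s\asymp\xi^2$ if $q<2$, and $s\asymp\xi$ if $q=2$. The estimates on $\lambda_\star$ follow.

(3) Let $q>2$ and fix a compact subset of $\cD$. By~\eqref{eq:key} and~\eqref{eq:edge}, there is $s_0>0$ such that $f>0$ and $(f-h)'<0$ on $(c_A,c_A+s_0]$, for all parameters in this subset. At a minimizer in this interval we would have $f=h>0$, hence $S''=(f-h)'<0$, which is impossible. So every minimizer other than $c_A$ satisfies $\lambda(a)\ge W_A(c_A+s_0)/\cA$, and this is bounded below.

A limit of minimizers is a minimizer. Hence $\cD_0$ is closed in $\cD$. Its boundary points are also limits of points at which $\Lambda\subset[\lambda_0,1]$, so $\Lambda$ contains a positive value there.

If $\xi>0$, then $S'(c_A)<0$. If $\xi=0$, then $h>f>0$ on $(c_A,c_A+s_0]$, so $S'<0$ on this interval. In both cases $c_A$ is not a minimizer, so $\xi<0$ on $\cD_0$.

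Finally, on the open set $\{\xi<0\}$, the points $c_B$ and $\bar x_B$ are simple zeros of $Y_B^2$ and of $Y_B$ respectively. They are thus analytic in the parameters. So is $S(c_A)=\int_{c_B}^{\bar x_B}Y_B$, as the change of variables $x=c_B+u^2$ shows. We have $\cA=S(c_A)$ on $\cD_0$, and $\cA<S(c_A)$ outside $\cD_0$. If $\cA$ were analytic at a boundary point of the interior of $\cD_0$, it would coincide with $S(c_A)$ around this point. The point would then be interior to $\cD_0$, a contradiction.
\end{proof}

\begin{rema}
The interior of $\cD_0$ is neither empty nor equal to $\cD$, by the proof of (1). Since $\cD$ is connected, the free energy does have singularities for every $q>2$. The value $2$ comes from the coefficient $q-2$ in~\eqref{eq:key}. A planar disk of type $A$ appears with weight $2$ in the exploration of a cluster, since it can be split off on either side. It appears with weight $q$ in the exploration of a dual cluster.
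\end{rema}

\section*{Table of notations}
\noindent
\begin{tabular}{p{2.8cm}p{11.5cm}}
$\alpha,\beta,q$ & weights of open edges, closed edges and clusters,\\
$\cD$ & interior of the domain of convergence of the planar series,\\
$Z_{n,g}$, $F_g$ & partition functions at fixed size and at fixed weights,\\
$A$, $B$ & types of the clusters and of the dual clusters,\\
$M_g$, $w_\ell$, $C$ & weights of maps with boundaries, of disks and of cylinders,\\
$D_m$ & weight of collections of maps of total complexity $m$,\\
$r_{k,l}$, $\mathbf G$ & weights of rings and of chains,\\
$c$ & growth rate of the disk weights,\\
$Y$, $W$, $\bar x$ & see~\eqref{eq:Y}, \eqref{eq:W} and Lemma~\ref{lem:Y},\\
$S$, $\cA$, $\Lambda$ & variational function, its minimum, and the optimal genus fractions,\\
$\Phi$ & exponential rate at a given genus fraction.
\end{tabular}

\end{document}
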